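\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,mathtools,mathrsfs,enumerate,parskip,lmodern}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\lc}{\lambda_{\mathsf c}}
\newcommand{\sfH}{\mathsf{H}}

\title{Critical contact processes on scale-free spatial networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the contact process at its critical infection rate on static random graphs with vertex set $\Z^d$, $d\ge2$, that contain the nearest-neighbour lattice and have heavy-tailed degrees and few long edges. For a general class of such graphs we prove that the critical process dies out, so that the phase transition is continuous. The probability of reaching distance $L$ decays polynomially, while the probability of surviving until time $t$ lies between two negative powers of $\log t$. For the Boolean model with degree exponent $\tau$ we show that the critical rate is positive whenever $\tau>d+1$, as conjectured by Jahnel, L\"uchtrath and M\"onch, and we determine critical exponents exactly when $\tau$ is close to $d+1$. With $\psi=d/(\tau-1)$, the critical process reaches distance $L$ with probability of order $L^{\psi-d}$ and survives until time $t$ with probability of order $(\log t)^{2-\tau}$, and the logarithm of the probability that it ever infects $x$ has mean of order $-|x|^{\psi}$. This exhibits, in every dimension $d\ge2$, a line of critical points with activated scaling and continuously varying exponents.

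\smallskip
\noindent{\footnotesize\textbf{AMS-MSC 2020}: 60K35 (primary); 05C82, 82B44 (secondary)}
\end{abstract}

\section{Background and motivation}
This paper concerns contact processes on spatial random graphs when the infection rate is exactly critical. We first recall what is known and what is expected at that point.

\subsection{Contact processes at criticality}
Let $G$ be a connected, locally finite graph with a root. In the contact process on $G$, every infected vertex recovers at rate $1$ and transmits the infection along each incident edge at rate $\lambda$. We write $\P_\lambda$ for its law and $\xi_t$ for the infected set at time $t$ when initially only the root is infected. The critical rate $\lc$ is the infimum of those $\lambda$ for which $\xi$ survives forever with positive probability. We refer to \cite{Liggett} for the graphical representation, self-duality and Harris' inequality, which we use freely.

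Once $\lc$ is known to be positive and finite, the next question is how the process behaves at $\lc$. On the nearest-neighbour lattice, the basic answer is due to Bezuidenhout and Grimmett \cite{BG}:

\emph{The critical contact process on $\Z^d$ dies out.}

Their argument repeatedly restarts the process from a fully infected box, and uses that all such boxes have the same surroundings. It has been extended to environments that refresh in time \cite{SW,SS}. In a static random environment, however, the surroundings of a box selected by the infection need not be typical. Extinction at criticality is known for i.i.d.\ infection rates on half-spaces, by a method that does not cover the whole space \cite{Yao}.

Static disorder is also expected to change the nature of the transition. The strong-disorder renormalisation group and simulations \cite{HIV,VFM} predict an \emph{infinite-randomness critical point}. There, time and length are related through \emph{activated scaling}, $\log t\approx L^\psi$, and the survival probability decays like a power of $\log t$. The number $\psi$ is called the \emph{tunnelling exponent}. For random quantum magnets, which are believed to have the same critical behaviour, Karevski et al.\ \cite{KLRKI} predicted that heavy-tailed disorder produces a line of such critical points, with exponents that depend on the tail index. Their evidence in two dimensions is numerical. We know of no proof of this picture for a contact process in dimension $d\ge2$.

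\subsection{Contact processes on spatial random graphs}
For random graphs with unbounded degrees, most work has addressed the prior question whether $\lc>0$. On supercritical Galton--Watson trees this holds if and only if the offspring law has an exponential moment \cite{HD,BNNS}. For Poisson--Gilbert graphs and Delaunay triangulations it was proved by M\'enard and Singh \cite{MS}. Jahnel, L\"uchtrath and M\"onch \cite{JLM} showed that, on the line, geometry can keep $\lc$ positive even for very heavy-tailed degrees. In higher dimensions they proved the following:

\emph{On the Boolean model on $\Z^d$, $d\ge2$, with degree exponent $\tau\in(2,d+1)$, one has $\lc=0$.}

They conjectured that $\lc>0$ if $\tau>d+1$ and long edges are rare. This is the regime studied here.

\subsection{Our contribution}
We prove that the phase transition on scale-free spatial networks is continuous, with quantitative bounds (Theorem~\ref{thm:general}). For the Boolean model we show that this transition takes place at a positive rate for all $\tau>d+1$ (Theorem~\ref{thm:boolean}). Our main result, Theorem~\ref{thm:exponents}, determines the critical two-point function on the logarithmic scale, the one-arm probability, the survival probability and the logarithm of the extinction time up to constant factors, for an interval of values of $\tau$ in every dimension $d\ge2$.

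The proofs compare two quantities at each length scale. One is the logarithm of the lifetime of the infection in a box. The other is the \emph{transmission cost} $-\log\P_\lambda(u\text{ ever infects }v)$, which satisfies the triangle inequality and can be treated like a passage time. If the process dies out, logarithmic lifetimes cannot be much larger than costs. Hubs make lifetimes long, so costs are large, uniformly in $\lambda<\lc$. This produces barriers on a positive proportion of all scales. The exact exponents come from two instabilities. If costs are much larger than $L^\psi$ at one scale, the process is strictly subcritical. If they are too small, hubs create shortcuts that lower them further, and the process survives.

Several ingredients are borrowed. Star graphs are used as in \cite{BBCS,MVY}. Disjoint routes improve moments as in \cite{CD}, and a choice of routes lowers mean passage times as in \cite{HW}. Lemma~\ref{lem:cross} combines the square-root trick with reflections, in the spirit of \cite{BG,Chayes}. Proposition~\ref{prop:msa} is a multiscale step of the kind used in \cite{Klein}, and the view of hubs as clusters with a range of influence goes back to \cite{MS}.

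\paragraph{Paper overview.} Section~\ref{sec:results} states the general theorem, then the results for specific models, and then what remains open. Section~\ref{sec:proofs} contains the proofs.

\section{Main results and discussion}\label{sec:results}
Throughout, $d\ge2$ and $|\cdot|$ is the supremum norm, which we also use for the length of an edge. We put $\Lambda_L(z)=\{x\in\Z^d\colon|x-z|\le L\}$ and $\Lambda_L=\Lambda_L(0)$. Let $\G$ be a random graph on $\Z^d$, rooted at $0$, with law $\bfP$. We work under the following assumptions.
\begin{description}
\item[(A.1)] $\G$ contains the nearest-neighbour lattice, and $\bfP$ is invariant under all automorphisms of that lattice.
\item[(A.2)] The subgraphs induced by pairwise disjoint vertex sets are independent, and bounded increasing functions of the edge set have non-negative covariance (the FKG inequality).
\item[(A.3)] $\G$ is \emph{sparse} and has \emph{few long edges}: there are $\Delta,\zeta>0$ such that $\bfE\deg(0)\le\Delta$ and
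\[
\bfP(\text{an edge longer than $L$ has an endpoint in }\Lambda_L)\le\Delta L^{-\zeta},\qquad L\ge1.
\]
\item[(A.4)] The degrees are \emph{heavy-tailed}: there are $c,\alpha>0$ with $\bfP(\deg(0)\ge k)\ge ck^{-\alpha}$ for all $k\ge1$.
\end{description}

We write $u\to v$ if the process started from $u$ ever infects $v$. The words ``in $\Lambda$'' refer to the process on the subgraph induced by $\Lambda$. Let
\[
\theta(\lambda)=\bfE\,\P_\lambda(\xi_t\ne\emptyset\text{ for all }t),\qquad
\pi_L(y)=\P_\lambda(y\to v\text{ for some $v$ with }|v-y|\ge L).
\]
For finite $\Lambda$, let $T_\Lambda$ be the median extinction time of the process in $\Lambda$ started from full occupancy. Both $\pi_L(y)$ and $T_\Lambda$ are functions of $\G$. Since $\bfP$ is ergodic, the critical rate of $\G$ almost surely equals $\lc=\inf\{\lambda\colon\theta(\lambda)>0\}$. Comparison with the lattice gives $\lc\le2/d\le1$, see \cite[Chapter~VI.4]{Liggett}.

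\begin{theorem}[Continuity of the phase transition]\label{thm:general}
Let $\G$ satisfy \textup{(A.1)--(A.4)} and suppose that $\lc>0$. There are $c,C>0$ such that, at $\lambda=\lc$, for all $L\ge1$ and $t\ge2$,
\[
\bfE\,\pi_L(0)\le CL^{-c}\qquad\text{and}\qquad
c(\log t)^{-\alpha}\le\bfE\,\P_{\lc}(\xi_t\ne\emptyset)\le C(\log t)^{-c}.
\]
In particular, the critical process dies out on almost every $\G$, and $\theta(\lambda)\to0$ as $\lambda\downarrow\lc$.
\end{theorem}

\subsection{Critical behaviour for specific graph models}
\subsubsection{Weight-dependent random connection models}
Give the sites of $\Z^d$ independent uniform marks $U_x\in(0,1)$. Given the marks, join $x$ and $y$ independently with probability $\varphi(U_x,U_y,\|x-y\|_2)$, where $\varphi$ is symmetric in the marks and non-increasing in each argument \cite{GHMM}, and add the nearest-neighbour edges. The resulting graph is a monotone function of independent variables and satisfies (A.1) and (A.2). Theorem~\ref{thm:general} therefore covers every such model that is sparse and has power-law degrees and few long edges: either $\lc=0$, or the transition at $\lc>0$ is continuous.

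\subsubsection{The Boolean model}
For $\gamma\in(0,1)$, define weights $W_x=U_x^{-\gamma}$ and radii $r_x=W_x^{1/d}$, and join distinct sites $x,y\in\Z^d$ if
\[
\|x-y\|_2\le r_x+r_y.
\]
This is the Boolean model of \cite{JLM}. Its degree exponent is $\tau=1+1/\gamma$. We put
\[
\psi=\gamma d=\frac d{\tau-1},
\]
so that the largest weight in $\Lambda_L$ is of order $L^\psi$. The condition $\tau>d+1$ is equivalent to $\psi<1$.

\begin{theorem}[Continuous phase transition in the Boolean model]\label{thm:boolean}
If $\tau>d+1$, then $\lc>0$ and the conclusions of Theorem~\ref{thm:general} hold.
\end{theorem}

We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants, depending on $d$ and $\tau$, for all large values of the argument.

\begin{theorem}[Critical exponents of the Boolean model]\label{thm:exponents}
For every $d\ge2$ there is $\tau_0>d+1$ such that, for $\tau\in(d+1,\tau_0)$ and $\lambda=\lc$,
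\begin{enumerate}[\upshape(i)]
\item $\bfE\big[-\log\P_{\lc}(0\to x)\big]\asymp|x|^\psi$,
\item $\bfE\,\pi_L(0)\asymp L^{\psi-d}$,
\item $\bfE\,\P_{\lc}(\xi_t\ne\emptyset)\asymp(\log t)^{2-\tau}$,
\item $\bfE\log T_{\Lambda_L}\asymp L^\psi$.
\end{enumerate}
\end{theorem}

\begin{remark}
The lower bounds in (iii) and (iv) come from a single hub and hold for every $\lambda>0$. The content of these two statements is that cooperation between hubs changes only constants, even at $\lc$. Criticality shows in (i) and (ii). Along a fixed lattice path, a hub of degree $k$ can pass the infection over a distance of order $k$. At $\lc$, with the help of smaller hubs, it reaches the much larger distance $k^{1/\psi}$. By (ii) and (iii), a critical epidemic conditioned to last until time $t$ typically travels no further than order $(\log t)^{1/\psi}$.
\end{remark}

\subsection{Potential extensions}
Our results leave several questions open. The proof gives no useful value for $\tau_0$. In view of \cite{KLRKI}, we expect the tunnelling exponent to become independent of $\tau$ beyond some crossover point. We do not determine near-critical exponents, and we do not show that the upper bound in Theorem~\ref{thm:exponents}(i) fails for every $\lambda<\lc$. Finally, Assumption (A.4) enters the proof of continuity only to guarantee stretched-exponential lifetimes. We believe that it is not needed for the conclusion.

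\begin{conjecture}
If $\G$ satisfies \textup{(A.1)--(A.3)}, then $\theta(\lc)=0$.
\end{conjecture}

\section{Proofs}\label{sec:proofs}
We always assume $\lambda\in(0,1]$. Length scales $\ell,L$, and ratios between them, are powers of two. Statements about other values of $L$ follow by monotonicity. We fix $\eta\in(0,1/8]$, to be specified for each theorem. Unless stated otherwise, constants $c,C$ depend only on $d,\eta,\Delta,\zeta$, and in particular not on $\lambda$. For a function of $\G$, $\|\cdot\|_q$ is the norm of $L^q(\bfP)$.

\subsection{Transmission costs and lifetimes}
This subsection uses only (A.1)--(A.3). For finite $\Lambda$ with at least two vertices and any initial state, the Markov property and monotonicity give
\begin{equation}\label{eq:life}
\P_\lambda(\text{the process in $\Lambda$ is alive at time }t)\le2^{-\lfloor t/T_\Lambda\rfloor}\le T_\Lambda/t.
\end{equation}
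So the mean extinction time is at most $2T_\Lambda$. Moreover $1\le T_\Lambda\le\exp(C|\Lambda|^2)$. For the upper bound, consider a unit time interval with no infection arrow and a recovery mark at every vertex.

The following estimate is well known \cite{BBCS,MVY}. We prove it because the dependence on $\lambda$ matters.

\begin{lemma}\label{lem:star}
There is an absolute constant $c_\star>0$ such that, if $c_\star\lambda^2k\ge1$, the process on a star with $k$ leaves, started from the centre, is alive at time $\exp(c_\star\lambda^2k)$ with probability at least $1/4$.
\end{lemma}
\begin{proof}
Let $n$ be the number of infected leaves, and suppress infections of leaves when $n=n_0:=\lfloor\lambda k/4\rfloor$. Let $f=(1+\lambda/2)^{-n}$ if the centre is infected, and twice this otherwise. With a healthy centre, $f$ has zero drift. With an infected centre and $n<n_0$, its drift is
\[
\Big(1+\frac{\lambda n}2-\frac{\lambda^2(k-n)}{2+\lambda}\Big)f\le\Big(1-\frac{\lambda^2k}8\Big)f\le0.
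\]
For $n=n_0$ the drift is at most $\epsilon:=\frac32(1+\lambda^2k/8)\e^{-\lambda^2k/12}$. Since $f=1$ initially and $f=2$ in the empty state, extinction by time $t$ has probability at most $(1+\epsilon t)/2$. This is at most $3/4$ for the stated $t$ if $c_\star$ is small.
\end{proof}

By \eqref{eq:life}, $T_\Lambda\ge\exp(c_\star\lambda^2k)/4$ whenever $\Lambda$ contains such a star.

Define the \emph{transmission cost}
\[
D_\Lambda(u,v)=-\log\P_\lambda(u\to v\text{ in }\Lambda).
\]
It is non-increasing in $\Lambda$ and in the edge set, and it is at most $\log(1+1/\lambda)$ for neighbours. By the strong Markov property, $D_\Lambda(u,w)\le D_\Lambda(u,v)+D_\Lambda(v,w)$. It need not be symmetric. We set
\begin{align*}
a(L)&=\bfE\,D_{\Lambda_{8L}}(0,Le_1),&
\bar a(L)&=\max_{\ell\le L}\,(L/\ell)^{2\eta}a(\ell),\\
X_L&=\max_{u,v\in\Lambda_L}D_{\Lambda_{2L}}(u,v),&
B_L&=\min\big\{D_{\Lambda_{3L}}(u,v)\colon u,v\in\Lambda_{3L},\ |u-v|\ge L\big\}.
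\end{align*}
Thus $a(L)$ is a mean cost at scale $L$, $X_L$ is the largest cost, and the \emph{barrier} $B_L$ is the smallest. Their translates by $z$ are denoted $X_L(z)$ and $B_L(z)$. For $\ell\le L$,
\begin{equation}\label{eq:abasic}
a(L)\le\frac L\ell\,a(\ell),\qquad
\bar a(\ell)\le\Big(\frac\ell L\Big)^{2\eta}\bar a(L),\qquad
\frac{L^{2\eta}}\Delta\le\frac{\bar a(L)}{\log(1+1/\lambda)}\le L.
\end{equation}
The first inequality follows from the triangle inequality. The lower bound in the third holds because the origin has to transmit before it recovers, so that $a(1)\ge\bfE\log(1+1/(\lambda\deg(0)))\ge\Delta^{-1}\log(1+1/\lambda)$.

\begin{lemma}\label{lem:X}
For all $L$, $\|X_L\|_2\le C\bar a(L)$.
\end{lemma}
\begin{proof}
Fix an integer $q\ge2d/\eta$ and let $L=M\ell$ with $M\ge17q+8$. Let $z,z'\in\ell\Z^d\cap\Lambda_L$ differ in one coordinate, and let $e$ be a unit vector in another coordinate direction. For $0\le i\le q$, let $\Sigma_i$ be the sum of $D_{\Lambda_{8\ell}(y)}(y,y')$ over consecutive points $y,y'$ of $\ell\Z^d$ on the segment from $z+17i\ell e$ to $z'+17i\ell e$. These $q+1$ sums are independent and have mean at most $2Ma(\ell)$. Their minimum exceeds $2sMa(\ell)$ with probability at most $s^{-q-1}$, so it has $L^q$-norm at most $CMa(\ell)$.

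To travel from $u$ to $v$ in $\Lambda_L$, move to $\ell\Z^d$, correct one coordinate at a time along the cheapest of the parallel segments, and then move to $v$. Apart from these $d$ segments, this takes at most $34qd+2$ steps, each of which costs at most $\max\{X_\ell(z)\colon z\in\ell\Z^d\cap\Lambda_{2L}\}$. All boxes used lie in $\Lambda_{2L}$. Hence
\[
\|X_L\|_q\le C_M\,a(\ell)+(34qd+2)(5M)^{d/q}\|X_\ell\|_q.
\]
Fix $M$ so large that the coefficient of $\|X_\ell\|_q$ is at most $M^\eta$. By \eqref{eq:abasic}, the ratio $f(L)=\|X_L\|_q/\bar a(L)$ satisfies $f(L)\le C_M+M^{-\eta}f(L/M)$, and $f(L)\le2dM\Delta$ for $L<M$. So $f$ is bounded.
\end{proof}

Let $p=p(d)\in(0,1/8)$ be the constant chosen in the next proof. Let $\Gamma(L)$ be a $(1-p)$-quantile of $\log T_{\Lambda_{2L}}$, and put
\[
\kappa_L=\tfrac12\exp(-\bfE X_L/p),\qquad t_L=\e^{\Gamma(L)}/\kappa_L.
\]
Call $z$ \emph{fast} at scale $L$ if, for all $u,v\in\Lambda_L(z)$, the process in $\Lambda_{2L}(z)$ started from $u$ infects $v$ by time $t_L$ with probability at least $\kappa_L$. This is an increasing event. By \eqref{eq:life} it occurs if $X_L(z)\le\bfE X_L/p$ and $\log T_{\Lambda_{2L}(z)}\le\Gamma(L)$, so it has probability at least $1-2p$.

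\begin{prop}[Lifetimes are bounded by costs]\label{prop:reservoir}
If $\theta(\lambda)=0$, then $\Gamma(L)\le C\bar a(L)$ for all $L$.
\end{prop}
\begin{proof}
Let $\varepsilon>0$ be a small absolute constant, let $K=K(d)$ be a large integer, and put $p=K^{-3/2}$. Fix $L$. The \emph{blocks} are the points $b\in3KL\Z^2\times\{0\}^{d-2}$. The \emph{candidates} of $b$ are the $n\ge K^2/81$ points of $(b+9L\Z^d)\cap\Lambda_{KL}(b)$. Their boxes $S(z)=\Lambda_{4L}(z)$ are disjoint. For each candidate $z$ fix a \emph{route}: a connected subset of the grid $L\Z^d\cap\Lambda_{3KL}(b)$, of size at most $C_dK$, that contains the grid points of $S(z)$, the point $b$ and the four neighbouring blocks. Put
\[
m=2C_dK+2,\quad V=|\Lambda_{4L}|,\quad I=\lceil2\varepsilon^{-2}\log(2V)\rceil,\quad s_i=(8V/\varepsilon)^i\,m\,t_L\,\kappa_L^{-m}.
\]
By Lemma~\ref{lem:X} and \eqref{eq:abasic}, $\log s_I\le\Gamma(L)+C\bar a(L)$. We show that $\Gamma(2L)\le\log s_I$. Since $\Gamma(1)\le C$, summing over scales then proves the proposition. Suppose instead that $\Gamma(2L)>\log s_I$.

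\emph{Step 1: a chain of reservoirs.} Call $z$ a \emph{reservoir} if $T_{S(z)}\ge s_I$. This event is increasing and has probability $p'\ge p$. Write $\sigma_w(s)$ for the probability that the process in $S(z)$ started from $w$ is alive at time $s$. The box of a reservoir contains a vertex $w$ with $\sigma_w(s_I)\ge1/(2V)$. For at least half of the indices $0\le i<I$ we then have
\begin{equation}\label{eq:plateau}
\sigma_w(s_i)\ge1/(2V)\qquad\text{and}\qquad\sigma_w(s_{i+1})\ge(1-\varepsilon^2)\sigma_w(s_i).
\end{equation}
Hence there is a deterministic $i$ such that, with probability at least $p'/2$, the candidate $z$ is a reservoir with a vertex $w$ satisfying \eqref{eq:plateau}. Fix this $i$ and call such reservoirs \emph{stable}.

Call a block \emph{good} if it has a stable reservoir whose route consists of fast points. By Chebyshev's inequality, a block has fewer than $np'/4$ stable reservoirs with probability at most $8/(np)$. By the FKG inequality, the expected number of its reservoirs whose route contains a point that is not fast is at most $np'\cdot2pC_dK$. So a block fails to be good with probability at most $8/(np)+8pC_dK$, which tends to $0$ as $K\to\infty$. Goodness of $b$ is determined by the subgraph on $\Lambda_{4KL}(b)$.

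By \cite{LSS}, a family of events with a fixed range of dependence dominates an independent family of any prescribed density below one, provided its own probabilities are close enough to one. So for large $K$ there is, with positive probability, an infinite north-east path of good blocks $b_0,b_1,\dots$. Fix such a graph. Let $S_j$ and $w_j$ be the box and the distinguished vertex of the chosen reservoir of $b_j$, and let $Q_j=\Lambda_{7KL}(b_j)$. Following the routes shows that, for $j'\in\{j,j+1\}$, the process in $Q_j$ started from any vertex of $S_j$ infects $w_{j'}$ by time $mt_L$ with probability at least $\kappa_L^m$.

\emph{Step 2: survival.} Put $s=s_i$ and $t_*=s_{i+1}/2=4Vs/\varepsilon$. Say that a set $A$ \emph{charges} $S_j$ if the process in $S_j$ started from $A\cap S_j$ is alive at time $t_*$ with probability at least $1-\varepsilon$. We claim that in this case the process in $Q_j$ started from $A\cap S_j$ charges $S_{j'}$ at time $t_*$ with probability at least $1-3\varepsilon$.

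Make successive attempts in the graphical representation. In each attempt, choose a vertex of $S_j$, currently infected if possible. Follow its descendants in $Q_j$ until they reach $w_{j'}$ or time $mt_L$ has passed. If they reach $w_{j'}$, follow the descendants of $w_{j'}$ in $S_{j'}$ for time $s$, and call the attempt successful if these are then still alive. The expected time between the start of an attempt and the next arrival at $w_{j'}$, not counting the periods of length $s$, is at most $mt_L\kappa_L^{-m}\le s$. Each arrival leads to success with probability at least $1/(2V)$. So the first success is completed after an expected time of at most $4Vs=\varepsilon t_*$, and by time $t_*$ with probability at least $1-\varepsilon$.

By \eqref{eq:plateau}, the successful family dies before time $2t_*$ with probability at most $\varepsilon^2$. By the Markov property at time $t_*$, the probability that the success is completed by $t_*$ but the family does not then charge $S_{j'}$ is at most $\varepsilon$. Finally, with probability at least $1-\varepsilon$, the box $S_j$ contains an infected vertex throughout $[0,t_*]$, in which case the successful family is really infected. This proves the claim. The same argument shows that charging sets exist.

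Start from a finite set that charges $S_0$. Declare $(j,k)$ open if the state at time $kt_*$ does not charge $S_j$, or if the descendants in $Q_j$ of its part in $S_j$ charge both $S_j$ and $S_{j+1}$ at time $(k+1)t_*$. Given the past up to time $kt_*$, each $(j,k)$ is open with probability at least $1-6\varepsilon$. These events have a fixed range of dependence, since $Q_j\cap Q_{j'}=\emptyset$ for $|j-j'|\ge10$. Applying \cite{LSS} row by row, we see that for small $\varepsilon$ the open sites dominate supercritical oriented percolation. The process therefore survives with positive probability, which contradicts $\theta(\lambda)=0$.
\end{proof}

\begin{lemma}\label{lem:hub}
There is a constant $C_\star$ with the following property. Suppose that $\theta(\lambda)=0$, that $0$ is fast at scale $L$, and that $h\in\Lambda_L$ has at least $C_\star\bar a(L)/\lambda^2$ neighbours in $\Lambda_L$. Then $D_{\Lambda_{2L}}(h,v)\le2$ for all $v\in\Lambda_L$.
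\end{lemma}
\begin{proof}
Let $n=\lceil3/\kappa_L\rceil$. By Lemma~\ref{lem:X} and Proposition~\ref{prop:reservoir}, $nt_L\le\e^{C\bar a(L)}$. For large $C_\star$, Lemma~\ref{lem:star} shows that the star of $h$ stays infected until time $nt_L$ with probability at least $1/4$. If it is infected at time $kt_L$, then $v$ is reached by time $(k+1)t_L$ with conditional probability at least $\kappa_L$. So $v$ is reached with probability at least $1/4-(1-\kappa_L)^n\ge1/4-\e^{-3}>\e^{-2}$.
\end{proof}

The next lemma relates the barrier to the mean cost.

\begin{lemma}\label{lem:cross}
For all $R\ge1$ and $p_0>0$ there are $\varepsilon,p_1>0$ and $L_0$ such that the following holds whenever $L\ge L_0$ and $\bar a(L)\le Ra(L)$.
\begin{enumerate}[\upshape(i)]
\item $\bfP(B_L>a(L)/10)\ge\varepsilon$.
\item If $\bfP(B_L\le a(L)/10)\ge p_0$, then $\bfP\big(D_{\Lambda_{8L}}(0,Le_1)\le a(L)/2\big)\ge p_1$.
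\end{enumerate}
\end{lemma}
\begin{proof}
Write $a=a(L)$. By Lemma~\ref{lem:X} and \eqref{eq:abasic}, there is $\delta=\delta(R)\le1/8$ such that $\ell=\delta L$ satisfies $\bfE X_{2\ell}\le a/24$. For $z\in\ell\Z^d\cap\Lambda_{3L}$ and $z'\in\ell\Z^d$ with $|z-z'|=L/2$, let $\mathcal C(z,z')$ be the event that $D_{\Lambda_{3L}}(u,v)\le a/8$ for some $u\in\Lambda_{2\ell}(z)$ and $v\in\Lambda_{2\ell}(z')$. These events are increasing, and their number $n$ depends only on $\delta$ and $d$. Let $\rho$ be the largest of their probabilities.

Suppose that $B_L\le a/10$, the minimum being attained at $(u,v)$, and that no edge in $\Lambda_{3L}$ is longer than $\ell$. Every path from $u$ to $v$ visits a vertex $v'$ with $L/2\le|u-v'|\le L/2+\ell$. For one such $v'$ we have $D_{\Lambda_{3L}}(u,v')\le a/10+\log|\Lambda_{3L}|$, which is at most $a/8$ for large $L$ by \eqref{eq:abasic}. Then some $\mathcal C(z,z')$ occurs. By (A.3), a union bound and the FKG inequality,
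\begin{equation}\label{eq:sqrt}
\bfP(B_L\le a/10)\le\min\{n\rho,\,1-(1-\rho)^n\}+C\delta^{-d}\ell^{-\zeta}.
\end{equation}

By symmetry, $\rho$ is attained by a pair with $z'-z=w=(L/2,y)$, $y\in\Z^{d-1}$. Since $Le_1-w=(L/2,-y)$, there are lattice automorphisms taking $(z,z')$ to $(0,w)$ and to $(w,Le_1)$. Let $\mathcal C_1,\mathcal C_2$ be the corresponding images of $\mathcal C(z,z')$. Both involve only vertices of $\Lambda_{8L}$, and on their intersection
\[
D_{\Lambda_{8L}}(0,Le_1)\le a/4+X_{2\ell}(0)+X_{2\ell}(w)+X_{2\ell}(Le_1).
\]
On the complement, the left side is at most $X_L$. Taking expectations gives $a\le3a/8+CRa\sqrt{2(1-\rho)}$. So $1-\rho$ is bounded away from zero, and \eqref{eq:sqrt} yields (i).

In the situation of (ii), \eqref{eq:sqrt} gives $\rho\ge p_0/(2n)$ for large $L$. Each of the three variables $X_{2\ell}(\cdot)$ is at most $a/12$ with probability at least $1/2$. The FKG inequality yields (ii) with $p_1=p_0^2/(32n^2)$.
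\end{proof}

If the cost is not concentrated around its mean, a choice between two routes lowers the mean cost per unit length.

\begin{lemma}\label{lem:two}
For every $p_1>0$ there is $m\ge4$ such that $\bfP\big(D_{\Lambda_{8L}}(0,Le_1)\le a(L)/2\big)\ge p_1$ implies $a(mL)\le(m-1)a(L)$.
\end{lemma}
\begin{proof}
Write $a=a(L)$. For $0\le i<m$, let $Y_i$ be the translate of $D_{\Lambda_{8L}}(0,Le_1)$ by $iLe_1$, and let $Y_i'$ be its translate by $iLe_1+17Le_2$. The two families are independent. Moving to the second line and back has mean cost at most $34a$. For any event $E$ determined by the $Y_i$, we may use the first line on $E$ and the second otherwise. This gives
\[
a(mL)\le(m+34)a-\sum_i\bfE[(a-Y_i)\1_E].
\]
The $n=\lceil m/17\rceil$ variables $Y_i$ with $i\in17\Z$ are independent, and each is at most $a/2$ with probability $p'\ge p_1$. Let $k$ be a mode of the binomial law with parameters $n-1$ and $p'$. By Chebyshev's inequality it has mass at least $c/\sqrt n$. Let $E$ be the event that more than $k$ of these $n$ variables are at most $a/2$. By the FKG inequality, every term of the sum is non-negative. For $i\in17\Z$, conditioning on the other $n-1$ variables shows that the term equals the mass of $k$ times $\bfE[(a-Y_i)\1\{Y_i\le a/2\}]$. The sum is therefore at least $cp_1a\sqrt n/2$, which exceeds $35a$ for large $m$.
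\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
Here constants may depend on $\bfP$. Let $k$ be large and $r=\lceil k^{2\alpha/\zeta}\rceil$. By (A.3) and (A.4), the origin has at least $k$ neighbours in $\Lambda_r$ with probability at least $ck^{-\alpha}$. Considering $k^{2\alpha}$ disjoint translates of $\Lambda_r$, we find $\eta\in(0,1/8]$ such that, for large $L$, the subgraph on $\Lambda_L$ contains a star with at least $L^{4\eta}$ leaves with probability at least $1/2$.

Let $\lambda\in[\lc/2,\lc)$. All estimates below are uniform in such $\lambda$. Lemma~\ref{lem:star} and Proposition~\ref{prop:reservoir} give $\bar a(L)\ge cL^{4\eta}$ for large $L$. The function $g(\ell)=\ell^{-2\eta}\bar a(\ell)$ satisfies $g(1)\le C$ and $g(2\ell)\le2g(\ell)$, and $g(2\ell)>g(\ell)$ only if $\bar a(2\ell)=a(2\ell)$. Since $g(L)\ge cL^{2\eta}$, at least $c\log L$ scales $\ell\le L$ satisfy $\bar a(\ell)=a(\ell)$. We apply Lemma~\ref{lem:cross}(i) with $R=1$. For any fixed $M$ and all large $L$, it gives scales $\ell_1<\dots<\ell_n\le L$ with
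\[
n\ge c_M\log L,\qquad\ell_{i+1}\ge M\ell_i,\qquad\bfP(B_{\ell_i}>c\ell_i^{2\eta})\ge\varepsilon.
\]

These barriers are not independent, so we use spatial averaging. Let $Y_\ell$ be the average of $\pi_\ell(y)$ over $y\in[0,\ell)^d\cap\Z^d$. Define $\tilde\pi_\ell(y)$ like $\pi_\ell(y)$, but for the process in $\Lambda_{2\ell}(y)$, and let $\tilde Y_\ell$ be the corresponding average. By (A.3), $\|\pi_\ell(y)-\tilde\pi_\ell(y)\|_2\le C\ell^{-\zeta/2}$.

Let $\ell=\ell_i$ and $\ell'=\ell_{i+1}$, and let $Z$ be the average of $\tilde\pi_\ell(y)$ over $[0,\ell')^d\cap\Z^d$. If no edge longer than $\ell'$ meets $\Lambda_{2\ell'}$, then $Y_{\ell'}\le|\Lambda_{3\ell'}|\e^{-B_{\ell'}}$. Since also $\pi_{\ell'}\le\pi_\ell$,
\[
\|Y_{\ell'}\|_2\le\big\|Z\,\1\{B_{\ell'}\le c(\ell')^{2\eta}\}\big\|_2+C\ell^{-\zeta/2}
\le\sqrt{1-\varepsilon}\;\bfE Z+\|Z-\bfE Z\|_2+C\ell^{-\zeta/2}.
\]
The variable $Z$ is an average of at least $M^d$ translates of $\tilde Y_\ell$, each independent of all but boundedly many of the others. So $\bfE Z\le\|\tilde Y_\ell\|_2$ and $\|Z-\bfE Z\|_2\le CM^{-d/2}\|\tilde Y_\ell\|_2$. For $M$ large we obtain
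\[
\|Y_{\ell_{i+1}}\|_2\le(1-\varepsilon/4)\|Y_{\ell_i}\|_2+CM^{-(i-1)\zeta/2}.
\]
Therefore $\bfE\pi_L(0)\le\|Y_{\ell_n}\|_2\le C\e^{-cn}\le CL^{-c}$.

On a locally finite graph, $\pi_L(0)$ is an absorption probability of a finite Markov chain, and so it is continuous in $\lambda$. By bounded convergence, the estimate extends to $\lambda=\lc$. A process confined to a finite set dies out, so $\theta(\lambda)\le\bfE\pi_L(0)$ for all $\lambda$ and $L$. This gives $\theta(\lc)=0$ and $\theta(\lambda)\to0$ as $\lambda\downarrow\lc$.

By \eqref{eq:life}, $\bfE\,\P_{\lc}(\xi_t\ne\emptyset)\le CL^{-c}+t^{-1}\exp(CL^{2d})$. Taking $L$ to be a small multiple of $(\log t)^{1/(2d)}$ gives the upper bound in time. The lower bound follows from Lemma~\ref{lem:star} on the event $\{\deg(0)\ge C\log t\}$.
\end{proof}

\subsection{Analysis of the Boolean model}
From now on, $\G$ is the Boolean model with $\psi<1$, and $\eta=\min\{\psi,1/2\}/4$. We have $\bfP(W_0>w)=w^{-d/\psi}$ for $w\ge1$, and hence $\bfE W_0\le2$. Put
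\[
N(y)=\#\{z\colon|z-y|\le2r_z\}\ge1.
\]
This is a sum of independent indicators with bounded mean. It counts every neighbour of $y$ whose radius is at least $r_y$, and the other neighbours lie within distance $2r_y$. Hence $\deg(y)\le6^dW_yN(y)$, and also $\deg(y)\le5^dW_y+N(y)$. An edge longer than $L$ that meets $\Lambda_L$ has an endpoint $x$ with $r_x>L/2$ and $|x|\le4r_x$. The expected number of such $x$ is at most $CL^{-d}$. So (A.3) holds with $\zeta=1$ and $\Delta=\Delta(d)$. Any $h\in\Lambda_L$ has at least $c\min\{W_h,L^d\}$ neighbours in $\Lambda_L$, which gives (A.4). In particular, for $\psi\ge1/2$ the constants $c,C$ depend only on $d$.

To bound lifetimes from above we use the following inequality, which holds on any finite graph.

\begin{lemma}\label{lem:mass}
Let $\vartheta_t(y)$ be the probability that the process in a finite set $\Lambda$, started from $y$, is alive at time $t$. If $t\ge|\Lambda|^2$, then
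\[
\log T_\Lambda\le\log t+5+2\lambda\sum_{\{y,z\}}\vartheta_t(y)\vartheta_t(z),
\]
where the sum runs over the edges inside $\Lambda$.
\end{lemma}
\begin{proof}
By self-duality, $\vartheta_s(y)$ is also the probability that $y$ is infected at time $s$ when all of $\Lambda$ is infected initially. The forward equation and Harris' inequality give
\[
\vartheta_s(y)\le-\partial_s\vartheta_s(y)+\lambda(1-\vartheta_s(y))\sum_{z\sim y}\vartheta_s(z).
\]
Since $\vartheta_s(y)$ is non-increasing in $s$, there is $s\in[t,2t]$ with $\sum_y|\partial_s\vartheta_s(y)|\le|\Lambda|/t$. Also $1-\vartheta_s(y)\ge1/(2|\Lambda|)$, because $y$ may recover before time $1$ without transmitting. Multiplying by $\vartheta_s(y)/(1-\vartheta_s(y))$ and summing, we get
\[
\sum_y\frac{\vartheta_s(y)^2}{1-\vartheta_s(y)}\le\mu:=2+2\lambda\sum_{\{y,z\}}\vartheta_t(y)\vartheta_t(z).
\]
The process is extinct at time $2s$ unless, for some $y$, there are infection paths from time $0$ to $(y,s)$ and from $(y,s)$ to time $2s$. For given $y$, this increasing event has probability $\vartheta_s(y)^2$. By Harris' inequality, extinction by time $4t$ has probability at least $\prod_y(1-\vartheta_s(y)^2)\ge\e^{-\mu}$. Thus $T_\Lambda\le4t\lceil\e^\mu\rceil$.
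\end{proof}

Fix an integer $q\ge2d/\eta$, then a power of two $M$, and then $p_0\in(0,1/2)$, such that
\begin{equation}\label{eq:constants}
15^d(2M^d)^{1/q}\le M^\eta,\qquad2\cdot3^dM^{dq}p_0\le1,\qquad4\cdot5^dp_0^{1/(2\cdot7^d)}\le1.
\end{equation}
Put $\Phi(L)=\lambda^2L^\psi+L^\eta$, and consider the condition
\[
\sfH(L)\colon\qquad\bfP\big(B_\ell>3d\log(7\ell)\big)>1-p_0\quad\text{for all }\ell\le L.
\]

\begin{prop}[Barriers bound lifetimes]\label{prop:energy}
If $\sfH(L)$ holds, then
\begin{equation}\label{eq:arm}
\bfE\,\pi_L(0)+\bfE\,\P_\lambda\big(\xi_{\exp(C\Phi(L))}\ne\emptyset\big)\le CL^{\psi-d},
\end{equation}
and $\bfE\log T_{\Lambda_{kL}}\le Ck^d\Phi(L)$ for all $k\ge1$.
\end{prop}
\begin{proof}
Let $L_j=M^j$. A \emph{$j$-cell} is a set $(z+[0,L_j)^d)\cap\Z^d$ with corner $z\in L_j\Z^d$. Its \emph{children} are the $(j-1)$-cells inside it, and its \emph{ancestors} are the cells of higher level that contain it. Call it \emph{good} if
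\[
B_{L_j}(z)>3d\log(7L_j)\qquad\text{and}\qquad\log T_{\Lambda_{3L_j}(z)}\le C_0\Phi(L_j),
\]
and \emph{bad} otherwise. The large constant $C_0$ is chosen at the end, and no other constant in Steps 1 and 2 depends on it. Call a cell \emph{marked} if it or one of its $3^d-1$ neighbours of the same level is bad.

Suppose that cells of all levels $j\le J$ are bad with probability at most $2p_0$. Put $t=\exp(2C_0\Phi(L_J))$. For large $C_0$ we have $\sqrt t\ge(7L_{J+1})^{2d}$. Let $\vartheta(y)$ be the probability that the process on $\G$ started from $y$ is alive at time $t$ or reaches distance at least $L_J$ from $y$. We claim that
\begin{equation}\label{eq:density}
\bfE[N(0)\vartheta(0)]\le CL_J^{-d}\big(L_J^\eta+\lambda L_J^\psi\big).
\end{equation}

\emph{Step 1: assigning sites to cells.} For a site $y$, let $x(y)$ be the vertex of largest radius among the finitely many $x$ with $|x-y|\le4r_x$. Let $j(y)$ be the largest level $j\le J$ at which the cell of $y$ is good, if there is one. Call $y$ \emph{sealed} if $j=j(y)$ exists and $r_{x(y)}\le L_j/2$.

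If $y$ is sealed, no edge longer than $L_j$ has an endpoint at distance less than $L_j$ from $y$. Indeed, the endpoint $x$ of such an edge with the larger radius would satisfy $r_x>L_j/2$ and $|x-y|<4r_x$. So until it first reaches distance $L_j$, the process stays in $\Lambda_{3L_j}(z)$, where $z$ is the corner of the $j$-cell of $y$. By goodness and \eqref{eq:life}, $\vartheta(y)\le2(7L_j)^{-2d}$. Also $N(y)\le(3L_j)^d$. We assign $y$ to this cell. The sealed sites assigned to one cell contribute at most $2$ to $\sum_yN(y)\vartheta(y)$.

If $y$ is not sealed, let $x=x(y)$, put $w_k=L_k^\psi$, and let $k\ge1$ be the \emph{class} of $x$, defined by $w_{k-1}<W_x\le w_k$. We assign $y$ to the $k$-cell of $x$. For $k<i\le J$ we have $L_i\ge4r_x$. Hence the $i$-cell of $y$ is bad, and the $i$-cell of $x$ is marked. By the choice of $x$, we have $W_y\le w_k$, and $N(y)$ equals
\[
N_k(y)=\#\{z\colon W_z\le w_k,\ |z-y|\le2r_z\}.
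\]
Looking at the first jump of the process gives $\vartheta(y)\le\lambda\deg(y)+\e^{-t}$.

In both cases, $y$ is assigned to a cell whose ancestors up to level $J$ are all marked. The sum of $N(y)(\vartheta(y)-\e^{-t})$ over the sites assigned to a $k$-cell $Q$ is at most
\[
S(Q)=2+6^d\lambda\sum_{x\in Q\text{ of class }k}\ \sum_{y\colon|y-x|\le4w_k^{1/d}}(W_y\wedge w_k)N_k(y)^2.
\]
Define $Y(Q)=S(Q)+Z(Q)$, where $Z(Q)=0$ for $0$-cells and otherwise
\[
Z(Q)=\1\{Q\text{ is marked}\}\sum_{Q'\text{ child of }Q}Y(Q').
\]
Write $S_j,Y_j,Z_j$ for these variables on a fixed $j$-cell. Sites assigned to a $k$-cell lie within distance $4L_k$ of it. Summing over a large box, separately for each level, and dividing by its volume gives
\begin{equation}\label{eq:transport}
\bfE[N(0)\vartheta(0)]\le C\e^{-t}+L_J^{-d}\,\bfE Y_J+\sum_{k>J}L_k^{-d}\,\bfE S_k.
\end{equation}

\emph{Step 2: moments.} A sum $\Sigma$ of independent $[0,1]$-valued variables satisfies $\bfE\e^\Sigma\le\e^{2\bfE\Sigma}$, so a bound on its mean bounds all its moments. We use this three times in the expansion of the $q$-th power of the double sum in $S_k$. First, given the weights at the at most $2q$ sites $x,y$ of one term, the product of the factors $N_k(y)^2$ has bounded expectation, by H\"older's inequality. Second, given the weights at the $q$ sites $x$, each sum $\sum_y(W_y\wedge w_k)$ has $L^q$-norm at most $Cw_k$, since it has at most $Cw_k$ terms. Third, the number of vertices of class $k$ in $Q$ has mean at most $L_k^dw_{k-1}^{-d/\psi}=M^d$. Altogether,
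\[
\|S_k\|_q\le C(1+\lambda L_k^\psi).
\]

For a $j$-cell with corner $z$, the variable $Z(Q)$ is determined by the weights in $\Lambda_{7L_j}(z)$. So the children of a cell split into $15^d$ families, within each of which the variables $Z(Q')$ are independent. If $\nu$ members of such a family are non-zero, the $q$-th power of their sum is at most $\nu^{q-1}\sum Z(Q')^q$. Each member is non-zero with probability at most $2\cdot3^dp_0$. By independence and \eqref{eq:constants}, the sum over a family of $(j-1)$-cells has $q$-th moment at most
\[
M^d\big(1+2\cdot3^dM^{dq}p_0\big)\|Z_{j-1}\|_q^q\le2M^d\|Z_{j-1}\|_q^q.
\]
Therefore $\|Z_j\|_q\le M^d\|S_{j-1}\|_q+M^\eta\|Z_{j-1}\|_q$ for $j\le J$. Since $\psi\ge4\eta$, iteration gives $\|Y_J\|_q\le C(L_J^\eta+\lambda L_J^\psi)$. Inserting these bounds in \eqref{eq:transport} proves \eqref{eq:density}.

\emph{Step 3: induction.} In Lemma~\ref{lem:mass}, attribute each edge to its endpoint of smaller radius. The edge sum is then at most $\sum_{y\in\Lambda}N(y)\vartheta(y)$. By \eqref{eq:density},
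\begin{equation}\label{eq:Tbound}
\log T_\Lambda\le\log(t\vee|\Lambda|^2)+5+F_\Lambda,\qquad F_\Lambda\ge0,\qquad\bfE F_\Lambda\le C|\Lambda|L_J^{-d}\Phi(L_J).
\end{equation}
Take $\Lambda=\Lambda_{3L_{J+1}}$. By Markov's inequality, with probability at least $1-p_0$ we have $\log T_\Lambda\le(2C_0+C)\Phi(L_J)$. Since $\Phi(L_{J+1})\ge M^\eta\Phi(L_J)\ge3\Phi(L_J)$, this is at most $C_0\Phi(L_{J+1})$ for large $C_0$. If $L_{J+1}\le L$, then $\sfH(L)$ shows that $(J+1)$-cells are bad with probability at most $2p_0$. The same holds for $0$-cells, because $T_{\Lambda_3}\le C$. By induction, \eqref{eq:density} and \eqref{eq:Tbound} hold for the largest $J$ with $L_J\le L$. Both assertions follow.
\end{proof}

Once lifetimes are small compared with barriers, barriers add up along paths.

\begin{prop}[Propagation of barriers]\label{prop:msa}
There is $K_0$ such that for every $K\ge K_0$ there is $A_K$ with the following property. If $\ell\ge A_K$, $b\ge A_K\Phi(\ell)$, $\sfH(K_0\ell)$ holds and $\bfP(B_\ell>b)>1-p_0$, then $\sfH(K\ell)$ holds and
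\[
\bfP(B_{k\ell}>kb/16)>1-p_0,\qquad a(k\ell)\ge kb/32\qquad\text{for }K_0\le k\le K.
\]
\end{prop}
\begin{proof}
Let $\Lambda=\Lambda_{8k\ell}$, $n=k/4$ and $\Xi=1+2|\Lambda|T_\Lambda$. Partition $\Z^d$ into cells of side $\ell$ with corners $z\in\ell\Z^d$, and call a cell \emph{blocking} if $B_\ell(z)>b$. A \emph{chain} is a sequence of $n$ distinct cells meeting $\Lambda$ in which consecutive corners are at distance at most $2\ell$. Cells whose corners are congruent modulo $7\ell$ are blocking independently. So the probability that some chain has fewer than $n/2$ blocking cells is at most
\[
(17k)^d\,5^{dn}\,2^np_0^{n/(2\cdot7^d)}\le(17k)^d2^{-n},
\]
which is at most $p_0/4$ for $k\ge K_0$ if $K_0$ is large. For large $A_K$, Proposition~\ref{prop:energy} and Markov's inequality give $\log(|\Lambda|\Xi)<b/8$ outside an event of probability $p_0/4$. By (A.3), no edge in $\Lambda$ is longer than $\ell$, again outside an event of probability $p_0/4$. Fix a graph outside these three exceptional events.

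Consider an infection path in $\Lambda$ from $u$ to $v$, where $|u-v|\ge k\ell$. Put $u_0=u$. Given $u_i$, let $v_i$ be the position of the path at its last visit to the cell of $u_i$, and let $u_{i+1}$ be its first later position at distance at least $\ell$ from $v_i$. The cells of the $u_i$ are distinct, and consecutive corners are at distance at most $2\ell$. If the construction stops at $v_i$, then $|u-v|<(2i+2)\ell$. Hence $u_n$ is defined, and the cells of $u_0,\dots,u_{n-1}$ form a chain. The piece of the path from $v_i$ to $u_{i+1}$ stays in $\Lambda_{3\ell}(z_i)$, where $z_i$ is the corner of the cell of $u_i$.

For $x,y\in S\subset\Lambda$, call a time an \emph{arrival} if an infection path in $S$ from $(x,0)$ enters $y$ along an arrow at that time. Count time $0$ as an arrival if $x=y$. After the first arrival, the process lives for an expected time of at most $2T_\Lambda$, and arrows into $y$ occur at rate at most $|\Lambda|$. So the expected number of arrivals is at most $\Xi\e^{-D_S(x,y)}$. Arrivals are stopping times, so these bounds multiply over the $2n$ pieces of the path. Each piece contributes at most $\Xi$, and the piece from $v_i$ to $u_{i+1}$ contributes at most $\Xi\e^{-b}$ if the cell of $u_i$ is blocking. Summing over the endpoints of the pieces gives
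\[
\P_\lambda(u\to v\text{ in }\Lambda)\le(|\Lambda|\Xi)^{2n}\e^{-bn/2}<\e^{-kb/16}.
\]
This proves the two displayed assertions. For large $A_K$ we have $kb/16\ge3d\log(7k\ell)$, and $\sfH(K\ell)$ follows.
\end{proof}

\begin{lemma}[Finite-size criterion for extinction]\label{lem:ext}
For every $\psi<1$ there is $A_\psi$ such that $\lambda<\lc$ whenever $\lambda<1$ and, for some $\ell\ge A_\psi$,
\begin{equation}\label{eq:criterion}
\sfH(K_0\ell)\text{ holds}\qquad\text{and}\qquad\bfP\big(B_\ell>A_\psi\Phi(\ell)\big)>1-p_0.
\end{equation}
\end{lemma}
\begin{proof}
Choose $k\ge K_0$ with $k/16\ge k^\psi$, and let $A_\psi=A_K$ with $K=K_0k$. Since $\Phi(k\ell)\le k^\psi\Phi(\ell)$, Proposition~\ref{prop:msa} shows that \eqref{eq:criterion} passes from $\ell$ to $k\ell$. So $\sfH(L)$ holds for all $L$, and $\theta(\lambda)=0$ by \eqref{eq:arm}. Condition \eqref{eq:criterion} involves finitely many finite graphs and strict inequalities between continuous functions of $\lambda$. It therefore also holds for slightly larger $\lambda$.
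\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
For every $L$ we have $B_L\ge-\log(\lambda|\Lambda_{3L}|)$. So for fixed $\ell\ge A_\psi$, condition \eqref{eq:criterion} holds when $\lambda$ is small. Hence $\lc>0$, and Theorem~\ref{thm:general} applies.
\end{proof}

\subsection{Critical exponents}
Now let $\psi\in[1/2,1)$, so that $\eta=1/8$. The constants $p_0$, $K_0$ and $A_K$ then depend on neither $\psi$ nor $\lambda$. The box $\Lambda_L$ contains a vertex of weight at least $L^\psi$ with probability at least $1/2$. By Lemma~\ref{lem:star}, for fixed $\lambda$ and large $L$,
\begin{equation}\label{eq:lowerT}
\bfP\big(\log T_{\Lambda_L}\ge c\lambda^2L^\psi\big)\ge1/2.
\end{equation}
If $\theta(\lambda)=0$, Proposition~\ref{prop:reservoir} thus gives $\bar a(L)\ge c\lambda^2L^\psi$ for large $L$. To apply Proposition~\ref{prop:msa} we need a large constant in place of $c$. This is where $\psi$ must be close to $1$.

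\begin{prop}[Hubs create shortcuts]\label{prop:shortcut}
For every $A\ge1$ there are $\psi_A<1$ and $\ell_A$, depending only on $A$ and $d$, such that $\psi>\psi_A$ and $\theta(\lambda)=0$ imply $\bar a(L)>A\lambda^2L^\psi$ for all $L\ge\ell_A$.
\end{prop}
\begin{proof}
Suppose that $u:=\bar a(L)\le A\lambda^2L^\psi$. By Lemma~\ref{lem:X} there is $\delta=\delta(d)$ with $\bfE X_{\delta L}\le u/16$. Consider the three increasing events that $X_{\delta L}\le u/8$, that $0$ is fast at scale $L$, and that $\Lambda_{\delta L}$ contains a vertex $h$ of weight at least $CAL^\psi$. The last one has probability at least $1-\exp(-\delta^d(CA)^{-2d})$. By the FKG inequality, all three occur with probability at least some $p_1=p_1(A,d)>0$. If $C$ and $\ell_A$ are large, then $h$ has at least $C_\star u/\lambda^2$ neighbours in $\Lambda_L$, and $u\ge16$ by \eqref{eq:abasic}. On the three events, Lemma~\ref{lem:hub} gives
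\[
D_{\Lambda_{8L}}(0,Le_1)\le u/8+2\le u/4.
\]

Let $m$ be given by Lemma~\ref{lem:two} for this $p_1$. If $a(L)\ge u/2$, that lemma yields $a(mL)\le(m-1)u$. If $a(L)<u/2$, the same bound follows from \eqref{eq:abasic}. For $\ell\le mL/2$, \eqref{eq:abasic} gives
\[
(mL/\ell)^{1/4}a(\ell)\le\max\{m^{1/4},2^{-3/4}m\}\,u\le(m-1)u.
\]
So $\bar a(mL)\le(m-1)u$. Define $\psi_A$ by $m^{\psi_A}=m-1$. For $\psi>\psi_A$, our supposition then holds at scale $mL$ as well, and induction gives $\bar a(m^nL)\le m^{n\psi_A}u$ for all $n$. This contradicts \eqref{eq:lowerT} and Proposition~\ref{prop:reservoir}.
\end{proof}

To start the final induction we need linear growth of graph distances, uniformly in $\psi$.

\begin{lemma}\label{lem:distance}
There is $c_0=c_0(d)>0$ such that, with probability tending to one as $\ell\to\infty$, uniformly in $\psi<1$, all $u,v\in\Lambda_{8\ell}$ with $|u-v|\ge\ell$ are at graph distance at least $c_0\ell$.
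\end{lemma}
\begin{proof}
By monotonicity we may take $\psi=1$, so that $\bfP(r_x>s)=s^{-d^2}$ for $s\ge1$. We use the following theorem of Martin \cite{Martin}. For i.i.d.\ non-negative scores on $\Z^d$ with distribution function $F$, let $G_n$ be the largest total score of a lattice-connected set of $n$ sites containing $0$. If $I_F=\int_0^\infty(1-F(s))^{1/d}\,\mathrm ds$ is finite, then $G_n/n$ converges almost surely to a limit of at most $C_dI_F$. Apply this to the scores $r_x\1\{r_x>s_0\}$, with $s_0$ so large that $C_dI_F<1/(40d)$. With probability tending to one, $G_n\le n/(40d)$ for all $n\ge\ell$.

Let $x_0,\dots,x_k$ be a self-avoiding path in $\G$ from $u$ to $v$, and put $s=\sum_ir_{x_i}\ge\ell/2$. The path and the origin lie in a lattice-connected set of $\lfloor20ds\rfloor$ sites. Hence $s\le s_0(k+1)+s/2$, and so $k\ge\ell/(8s_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
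\emph{Step 1: choice of constants.} All constants in this step depend only on $d$. Let $R_0=\max\{10,2/c_0\}$ and $R=32R_0$. Take $p_1$ and $L_0$ from Lemma~\ref{lem:cross} for $R$ and $p_0$, and then $m$ from Lemma~\ref{lem:two}. Choose $n$ with $(1-1/m)^n<1/R$ and a power of two $K_1\ge\max\{K_0,R^2\}$, and put
\[
K=K_0K_1m^n,\qquad A=2RR_0A_K.
\]
Choose $\ell_*\ge\max\{L_0,A_K,\ell_A\}$ so large that the event of Lemma~\ref{lem:distance} at scale $\ell_*$ has probability greater than $1-p_0$, and that \eqref{eq:abasic} gives $\bar a(\ell)\ge A\ell^\eta$ for all $\ell\ge\ell_*$. Call a scale $\ell\ge\ell_*$ \emph{admissible} if
\[
\sfH(K_0\ell)\text{ holds},\qquad\bar a(\ell)\le Ra(\ell),\qquad\bfP\big(B_\ell>a(\ell)/R_0\big)>1-p_0.
\]

Let $\Lambda=\Lambda_{8\ell_*}$. On the event of Lemma~\ref{lem:distance}, counting infection paths gives $\P_\lambda(u\to v\text{ in }\Lambda)\le\sum_{k\ge c_0\ell_*}(\lambda|\Lambda|)^k$ whenever $|u-v|\ge\ell_*$. So there is $\lambda_0\in(0,1)$ such that, for $\lambda\le\lambda_0$ and all such $u,v$,
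\[
D_\Lambda(u,v)>\ell_*\log(1+1/\lambda)/R_0\ge\bar a(\ell_*)/R_0.
\]
In particular $a(\ell_*)\ge\bar a(\ell_*)/(2R_0)$. Decreasing $\lambda_0$ ensures $\sfH(K_0\ell_*)$ as well. Thus $\ell_*$ is admissible for all $\lambda\le\lambda_0$.

Finally, let $A'=2\lambda_0^{-2}\log(1+1/\lambda_0)$. We require
\[
\psi>\max\{1/2,\psi_A,\psi_{A'}\}\qquad\text{and}\qquad\ell_{A'}^{\,1-\psi}<2,
\]
which defines $\tau_0$. If $\theta(\lambda_0)=0$, then Proposition~\ref{prop:shortcut} at $\lambda_0$ would give $\bar a(\ell_{A'})>\ell_{A'}\log(1+1/\lambda_0)$, contrary to \eqref{eq:abasic}. Hence $\lc\le\lambda_0$. From now on $\lambda=\lc$. By Theorem~\ref{thm:boolean}, $\lambda>0$ and $\theta(\lambda)=0$.

\emph{Step 2: every admissible scale $\ell$ is followed by another in $(\ell,K\ell]$.} By Proposition~\ref{prop:shortcut} and the choice of $\ell_*$, we have $\bar a(\ell)\ge A\Phi(\ell)/2$. So $b=a(\ell)/R_0$ is at least $A_K\Phi(\ell)$. Proposition~\ref{prop:msa} gives $\sfH(K\ell)$ and
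\begin{equation}\label{eq:linear}
a(k\ell)\ge ka(\ell)/R\qquad\text{for }K_0\le k\le K.
\end{equation}
For $K_1\le k\le K$, it follows from \eqref{eq:abasic} that
\[
\bar a(k\ell)\le\max\{k^{1/4}\bar a(\ell),\,ka(\ell)\}=ka(\ell)\le Ra(k\ell).
\]
So the scales $\ell_i=K_1m^i\ell$, $0\le i<n$, meet the first two requirements of admissibility. If $\ell_i$ fails the third, then $\bfP(B_{\ell_i}\le a(\ell_i)/10)\ge p_0$, and Lemmas~\ref{lem:cross}(ii) and~\ref{lem:two} give $a(m\ell_i)\le(m-1)a(\ell_i)$. If this happened for every $i<n$, we would get
\[
a(K_1m^n\ell)\le(m-1)^nK_1a(\ell)<K_1m^na(\ell)/R,
\]
contrary to \eqref{eq:linear}. So some $\ell_i$ is admissible.

\emph{Step 3: conclusion.} Constants may now depend on $\tau$. By Step 2, there is an unbounded sequence of admissible scales with bounded ratios. In particular, $\sfH(L)$ holds for all $L$. At $\lambda=\lc$, the criterion \eqref{eq:criterion} must fail, so every admissible $\ell\ge A_\psi$ has $a(\ell)\le R_0A_\psi\Phi(\ell)$. Combining this with Proposition~\ref{prop:shortcut}, we obtain
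\begin{equation}\label{eq:final}
\bar a(L)\le CL^\psi\ \text{ for all }L,\qquad\bfP(B_\ell>c\ell^\psi)>1/2\ \text{ for all admissible }\ell.
\end{equation}

The upper bound in (i) follows from \eqref{eq:final} and Lemma~\ref{lem:X}. For the lower bound, let $\ell$ be the largest admissible scale not exceeding $|x|$. If no edge longer than $\ell$ meets $\Lambda_\ell$, then $\P_{\lc}(0\to x)\le|\Lambda_{3\ell}|\e^{-B_\ell}$. Now use \eqref{eq:final} and (A.3).

The upper bounds in (ii) and (iv) are given by Proposition~\ref{prop:energy}. So is the one in (iii), on taking $L^\psi$ to be a small multiple of $\log t$, since $(\psi-d)/\psi=2-\tau$. The lower bound in (iv) follows from \eqref{eq:lowerT}.

For the two remaining lower bounds, let $E_w$ be the increasing event that some vertex $h$ with $\|h\|_2\le w^{1/d}$ has weight at least $w$. For large $w$, $\bfP(E_w)\ge cw^{1-d/\psi}=cw^{2-\tau}$. On $E_w$, the origin equals $h$ or is adjacent to it, so it infects $h$ with probability at least $\lc/2$. Taking $w=C\log t$ and applying Lemma~\ref{lem:star} gives the lower bound in (iii). For (ii), take $w=CL^\psi$. By the FKG inequality, with probability at least $cL^{\psi-d}$ the event $E_w$ occurs and $0$ is fast at scale $L$. In that case, \eqref{eq:final} and Lemma~\ref{lem:hub} give $\pi_L(0)\ge\e^{-2}\lc/2$.
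\end{proof}

\begin{thebibliography}{99}
\footnotesize
\bibitem{BBCS} N.~Berger, C.~Borgs, J.~T.~Chayes and A.~Saberi. On the spread of viruses on the internet. \emph{Proc.\ 16th ACM-SIAM Symposium on Discrete Algorithms} (2005), 301--310.
\bibitem{BG} C.~Bezuidenhout and G.~Grimmett. The critical contact process dies out. \emph{Ann.\ Probab.} 18 (1990), 1462--1482.
\bibitem{BNNS} S.~Bhamidi, D.~Nam, O.~Nguyen and A.~Sly. Survival and extinction of epidemics on random graphs with general degree. \emph{Ann.\ Probab.} 49 (2021), 244--286.
\bibitem{Chayes} L.~Chayes. On the critical behavior of the first passage time in $d\ge3$. \emph{Helv.\ Phys.\ Acta} 64 (1991), 1055--1071.
\bibitem{CD} J.~T.~Cox and R.~Durrett. Some limit theorems for percolation processes with necessary and sufficient conditions. \emph{Ann.\ Probab.} 9 (1981), 583--603.
\bibitem{GHMM} P.~Gracar, M.~Heydenreich, C.~M\"onch and P.~M\"orters. Recurrence versus transience for weight-dependent random connection models. \emph{Electron.\ J.\ Probab.} 27 (2022).
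\bibitem{HW} J.~M.~Hammersley and D.~J.~A.~Welsh. First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory. In \emph{Bernoulli, Bayes, Laplace Anniversary Volume}, Springer (1965), 61--110.
\bibitem{HIV} J.~Hooyberghs, F.~Igl\'oi and C.~Vanderzande. Strong disorder fixed point in absorbing-state phase transitions. \emph{Phys.\ Rev.\ Lett.} 90 (2003), 100601.
\bibitem{HD} X.~Huang and R.~Durrett. The contact process on random graphs and Galton--Watson trees. \emph{ALEA} 17 (2020), 159--182.
\bibitem{JLM} B.~Jahnel, L.~L\"uchtrath and C.~M\"onch. Phase transitions for contact processes on one-dimensional networks. arXiv:2501.16858 (2025).
\bibitem{KLRKI} D.~Karevski, Y.-C.~Lin, H.~Rieger, N.~Kawashima and F.~Igl\'oi. Random quantum magnets with broad disorder distribution. \emph{Eur.\ Phys.\ J.\ B} 20 (2001), 267--276.
\bibitem{Klein} A.~Klein. Extinction of contact and percolation processes in a random environment. \emph{Ann.\ Probab.} 22 (1994), 1227--1251.
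\bibitem{Liggett} T.~M.~Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{LSS} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. \emph{Ann.\ Probab.} 25 (1997), 71--95.
\bibitem{Martin} J.~B.~Martin. Linear growth for greedy lattice animals. \emph{Stochastic Process.\ Appl.} 98 (2002), 43--66.
\bibitem{MS} L.~M\'enard and A.~Singh. Percolation by cumulative merging and phase transition for the contact process on random graphs. \emph{Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.} 49 (2016), 1189--1238.
\bibitem{MVY} T.~Mountford, D.~Valesin and Q.~Yao. Metastable densities for the contact process on power law random graphs. \emph{Electron.\ J.\ Probab.} 18 (2013).
\bibitem{SS} M.~Seiler and A.~Sturm. Contact process in an evolving random environment. \emph{Electron.\ J.\ Probab.} 28 (2023).
\bibitem{SW} J.~E.~Steif and M.~Warfheimer. The critical contact process in a randomly evolving environment dies out. \emph{ALEA} 4 (2008), 337--357.
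\bibitem{VFM} T.~Vojta, A.~Farquhar and J.~Mast. Infinite-randomness critical point in the two-dimensional disordered contact process. \emph{Phys.\ Rev.\ E} 79 (2009), 011111.
\bibitem{Yao} Q.~Yao. Phase transition for the contact process in a random environment on $\Z^d\times\Z^+$. arXiv:1802.10459 (2018).
\end{thebibliography}

\end{document}
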